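\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\calclayout
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\def\R{\mathbb{R}}
\def\ree{\mathbb{R}^{n+1}}
\def\H{\mathcal{H}}
\def\B{\mathcal{B}}
\def\F{\mathcal{F}}
\def\SS{\mathcal{S}}
\def\w{\omega}
\def\pom{\partial\Omega}
\def\one{\mathbf{1}}
\def\Cp{\operatorname{Cap}}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\dv{\operatorname{div}}
\def\loc{\operatorname{loc}}

\begin{document}

\title[Elliptic measures and square functions on open sets]
{Elliptic measures and square function estimates on arbitrary open sets}
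\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cao, Martell, and Olivo proved that, in a 1-sided chord-arc domain, surface measure is absolutely continuous with respect to elliptic measure exactly when every bounded solution has an almost everywhere finite conical square function. We obtain a characterization of this kind for every open subset of $\ree$, $n\ge2$, and every finite measure on its boundary. No openness, connectivity, Ahlfors regularity, or capacity density condition is assumed. The square function is normalized by the capacity of the complement and is taken over approach regions which may choose a side of the boundary. Examples show that the original formulation fails at this level of generality. In 1-sided NTA domains ordinary cones can be used for every measure, and for Hausdorff measure so can the ordinary square function. As an application, the Ahlfors regular boundary of a corkscrew open set, connected or not, is rectifiable if and only if every bounded harmonic function has an almost everywhere finite conical square function.
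\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Harmonic measure and surface measure have the same null sets in simply connected planar domains with rectifiable boundary, by the theorem of F. and M. Riesz \cite{RR}, and in Lipschitz domains of any dimension, by Dahlberg's theorem \cite{D}. For a real elliptic operator $Lu=-\dv(A\nabla u)$ this can fail even in a half-space \cite{CFK,MM}. One therefore looks for properties of the solutions which detect the absolute continuity properties of the elliptic measure $\w_L$. The known results are either quantitative or qualitative.

On the quantitative side, $\w_L$ is an $A_\infty$ weight precisely when bounded solutions satisfy Carleson measure estimates. This holds in Lipschitz domains \cite{DJK,KKiPT} and in 1-sided chord-arc domains (CAD) \cite{CHMT}. In corkscrew open sets with Ahlfors-David regular (ADR) boundary, the Carleson estimates for harmonic functions characterize uniform rectifiability \cite{HMM,GMT}; see also \cite{AGMT,G}. For general $L$ in such sets, a partial form of the estimates is equivalent to a corona decomposition for $\w_L$ \cite{CHM}.

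The qualitative theory concerns the truncated conical square function
\[
S^r_\alpha u(x):=\bigg(\iint_{\Gamma^r_\alpha(x)}|\nabla u(Y)|^2\,\delta(Y)^{1-n}\,dY\bigg)^{1/2},\qquad x\in\pom,
\]
where $\delta=\dist(\cdot,\pom)$ and $\Gamma_\alpha^r(x)=\{Y\in\Omega\cap B(x,r):|Y-x|<(1+\alpha)\delta(Y)\}$. Cao, Martell, and Olivo \cite{CMO} showed that if $\Omega\subset\ree$ is a 1-sided CAD, $\mu$ is the surface measure $\sigma=\H^n|_{\pom}$, and $\alpha$ is large, then
\begin{equation}\label{eq:CMO}
\mu\ll\w_L\quad\Longleftrightarrow\quad S_\alpha^ru<\infty\ \ \mu\text{-a.e., for every bounded solution }u.
\end{equation}
Cao, Dom\'inguez, Martell, and Tradacete \cite{CDMT} extended \eqref{eq:CMO} to 1-sided NTA domains with the capacity density condition (CDC), with $\mu$ the elliptic measure of a second operator. Cao and Yabuta \cite{CY} treated degenerate operators, which we do not consider, and a class of doubling measures. These results all require the corkscrew and Harnack chain conditions, a doubling measure, and a boundary which is uniformly large at every scale.

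By contrast, $\H^n|_E\ll\w_{-\Delta}$ implies the rectifiability of a set $E$ of finite measure in any domain whatsoever \cite{AHM3TV}. It is natural to ask for a version of \eqref{eq:CMO} which is equally free of hypotheses. The literal statement is false, for three different reasons.
\begin{itemize}
\item Example 1. There are a corkscrew domain, whose boundary is an ADR subset of a hyperplane, and an operator for which $\sigma\ll\w_L$ while the right side of \eqref{eq:CMO} fails. The cones see both sides of the boundary, and only one side is good.
\item Example 2. There are a Wiener regular 1-sided NTA domain and a measure singular to harmonic measure for which the right side of \eqref{eq:CMO} holds. The complement is too thin for the weight $\delta^{1-n}$.
\item Example 3. Deleting a discrete set from a half-space changes neither $\w_L$ nor the bounded solutions. If the set is dense enough near the hyperplane, the cones there become empty near their vertices.
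\end{itemize}
The first two are constructed in Appendix \ref{app}. The purpose of this paper is to show that, once the square function is adapted to these phenomena, the equivalence holds with no hypothesis on $\Omega$ or on $\mu$.

With $\Cp$ denoting Newtonian capacity, set
\[
\kappa(X,r):=\Cp\big(\overline B(X,r)\setminus\Omega\big),\qquad \kappa^*(X,r):=\sup_{s\ge r}\,(r/s)^n\kappa(X,s).
\]
We always have $\kappa\le\kappa^*\lesssim r^{n-1}$, and under the CDC the three quantities are comparable for $X\in\pom$ and small $r$. For measurable $\Gamma\subset\Omega$ define
\begin{equation}\label{eq:SG}
S_\Gamma u(x):=\bigg(\iint_\Gamma\frac{|\nabla u(Y)|^2}{\kappa^*(x,|Y-x|)}\,dY\bigg)^{1/2}.
\end{equation}
The following regions take the place of cones.

\begin{definition}\label{def:region}
Let $\mu$ be a finite Borel measure on $\pom$ and let $\lambda,\theta,\varepsilon\in(0,1)$. An open ball $B$ of radius $r$ is \emph{good} if
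\[
\Cp(\overline B\setminus\Omega)\ge\theta r^{n-1}\qquad\text{and}\qquad \mu(sB)\le s^{1/\theta}\mu(B)\quad\text{for all }s\ge2.
\]
A \emph{window} of $B$ is a closed ball $P\subset20B$ with $\Cp(P\setminus\Omega)\ge\varepsilon r^{n-1}$. A point of $\pom$ is \emph{thick} if it lies in good balls of arbitrarily small radius. A measurable set $\Gamma\subset\Omega$ \emph{fills} a ball $P$ if $|P\setminus\Gamma|\le\lambda|P|$. It is an \emph{approach region} at $x\in\pom$ in either of these two cases:
\begin{enumerate}
\item[(i)] $x$ is thick, and $\Gamma$ fills some window of each sufficiently small good ball containing $x$;
\item[(ii)] $x$ is Wiener regular but not thick, and $\Gamma$ fills $B(x,r)$ for all small $r$.
\end{enumerate}
\end{definition}

In a half-space, a filled window is essentially an interior ball tangent to the boundary. Only one window is required for each good ball, so an approach region may choose a side. Our main result is the following.

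\begin{theorem}\label{thm:main}
Let $n\ge2$ and $\Lambda\ge1$, and choose $\lambda,\theta,\varepsilon$ sufficiently small, in this order, depending only on $n$ and $\Lambda$. Let $\Omega\subsetneq\ree$ be any open set, let $\mu$ be any finite Borel measure on $\pom$, and let $L$ be a real (not necessarily symmetric) elliptic operator with ellipticity constant $\Lambda$. The following are equivalent:
\begin{enumerate}
\item[(a)] $\mu\ll\w_L$.
\item[(b)] There are Borel sets $F_N$, $N\ge1$, which cover $\mu$-almost all of $\pom$, and approach regions $\Gamma(x)$ at the points $x\in F_N$, such that every bounded solution satisfies
\[
\int_{F_N}S_{\Gamma(x)}u(x)^2\,d\mu(x)\le C_N\|u\|_\infty^2 .
\]
\item[(c)] For every bounded solution $u$ and $\mu$-a.e.\ $x$ there is an approach region $\Gamma$ at $x$ with $S_\Gamma u(x)<\infty$.
\end{enumerate}
If $\mu$-a.e.\ point is thick, the denominator in \eqref{eq:SG} may be replaced by $|Y-x|^{n-1}$. This is always so when $\mu=\H^n|_E$ for a Borel set $E\subset\pom$ with $\H^n(E)<\infty$.
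\end{theorem}

\begin{remark}
The class of approach regions depends on $\Omega$, $\mu$, and $\Lambda$, but not otherwise on $L$. In (b) the regions are the same for all solutions, whereas in (c) they may depend on the solution. The existence of a region is part of both conditions. Thick points are Wiener regular, so only regular points have approach regions, and at those points the denominator in \eqref{eq:SG} is positive.
\end{remark}

In 1-sided NTA domains there is no need to change the cones. Set
\[
\SS_\alpha^ru(x):=\bigg(\iint_{\Gamma_\alpha^r(x)}\frac{|\nabla u(Y)|^2}{\kappa(x,\delta(Y))}\,dY\bigg)^{1/2}.
\]

\begin{theorem}\label{thm:NTA}
Let $\Omega\subset\ree$, $n\ge2$, be a 1-sided NTA domain. There is $\alpha_0$, depending only on $n$ and the 1-sided NTA constants, such that for every $\alpha\ge\alpha_0$, every elliptic operator $L$, and every Radon measure $\mu$ on $\pom$, the following are equivalent:
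\begin{enumerate}
\item[(a)] $\mu\ll\w_L$.
\item[(b)] $\mu$-a.e.\ point is Wiener regular, and there are $r>0$ and Borel sets $F_N$ covering $\mu$-almost all of $\pom$ such that $\|\SS_\alpha^ru\|_{L^2(F_N,\mu)}\le C_N\|u\|_\infty$ for every bounded solution $u$.
\item[(c)] $\mu$-a.e.\ point is Wiener regular, and $\SS^r_\alpha u<\infty$ $\mu$-a.e.\ for every bounded solution $u$ and every $r>0$.
\item[(d)] $\mu$-a.e.\ point is Wiener regular, and if $u(X)=\w_L^X(F)$ with $F$ a Borel set, then for $\mu$-a.e.\ $x$ there is $r_x>0$ with $\SS^{r_x}_\alpha u(x)<\infty$.
\end{enumerate}
\end{theorem}

Under the CDC every boundary point is regular and $\SS_\alpha^r\approx S_\alpha^r$. Hence Theorem \ref{thm:NTA} contains \eqref{eq:CMO} in the settings of \cite{CMO} and \cite{CDMT}. Appendix \ref{app} shows that neither the capacity in $\SS_\alpha^r$ nor the requirement of regularity can be dropped. For the ordinary square function we have the next result.

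\begin{theorem}\label{thm:classical}
Let $\Omega\subset\ree$, $n\ge2$, be an open set with the corkscrew condition and let $L$ be an elliptic operator. Suppose either that $\mu=\H^n|_E$ is locally finite, with $E\subset\pom$ Borel, or that $\Omega$ satisfies the CDC and $\mu$ is any Radon measure on $\pom$. Let $r>0$ and let $\alpha$ be large, depending only on $n$, $\Lambda$, and the corkscrew and CDC constants. If $S_\alpha^ru<\infty$ $\mu$-a.e.\ for every bounded solution $u$, then $\mu\ll\w_L$. The converse holds if $\Omega$ also satisfies the Harnack chain condition. If $\pom$ is ADR and $\mu=\sigma$, both assertions hold for every $\alpha>0$.
\end{theorem}

Thus, for surface measure, \eqref{eq:CMO} holds as stated without Ahlfors regularity, and one implication needs no connectivity either. By Example 1 the other implication does. For the Laplacian we can say more.

\begin{theorem}\label{thm:harmonic}
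Let $\Omega\subsetneq\ree$, $n\ge2$, be open, and let $\w$ be its harmonic measure.
\begin{enumerate}
\item[(i)] Let $E\subset\pom$ be Borel with $\H^n(E)<\infty$, and let $0<a\le a_0(n)$. Then $\H^n|_E\ll\w$ if and only if, for every bounded harmonic function $u$ and $\H^n$-a.e.\ $x\in E$, there is a measurable set $\Gamma\subset\Omega$ with
\[
|\Gamma\cap B(x,r)|\ge ar^{n+1}\ \text{ for small }r,\qquad\iint_\Gamma\frac{|\nabla u(Y)|^2}{|Y-x|^{n-1}}\,dY<\infty.
\]
In this case $E$ is rectifiable.
\item[(ii)] Suppose that $\Omega$ satisfies the corkscrew condition and $\pom$ is ADR, and let $\alpha,r>0$. Then $\pom$ is rectifiable if and only if $S_\alpha^ru<\infty$ $\sigma$-a.e.\ for every bounded harmonic function $u$.
\end{enumerate}
\end{theorem}

Part (ii) removes the Harnack chain condition from the corresponding result in \cite{CMO}, and is the qualitative counterpart of \cite{HMM,GMT}. The passage from absolute continuity to rectifiability is the theorem of \cite{AHM3TV}. In the setting of (ii) the reverse passage was already known \cite{ABoHM}.

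Several ideas come from earlier work. Building a bounded solution with a large square function out of a small set goes back to \cite{KKoPT,KKiPT}, and was adapted to null sets in \cite{CMO}. That construction uses the doubling of $\w_L$, and we replace it by a gliding hump argument with random choices. Potentials carried by small pieces of the boundary serve as test functions in \cite{GMT,AGMT}. Testing on just one component of each Whitney region is the idea behind the partial Carleson estimates of \cite{CHM}. Locating the right component through the size of the Green function is done, for ADR boundaries, in \cite{HLMN}.

Section \ref{sec:pre} collects definitions and PDE estimates. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and the other three theorems in Section \ref{sec:cones}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation and conventions}
We work in $\ree$, $n\ge2$. Balls $B(X,r)$ are open, $sB$ is the concentric dilate of $B$, and $|\cdot|$ is Lebesgue measure. Unless otherwise indicated, the constants $c$, $C$ and those implicit in $\lesssim$, $\approx$ depend only on $n$, $\Lambda$, and parameters which have already been fixed. We use the differentiation, density, and covering theorems for Radon measures in \cite[Chapters 2, 6, 16]{Mat}.

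\subsection{Some definitions}
For compact $K$, $\Cp(K)$ is the infimum of $\iint|\nabla\phi|^2$ over $\phi\in C_c^\infty(\ree)$ with $\phi\ge1$ on $K$. We write ``q.e.''\ for ``outside a set of capacity zero''. Put
\[
\gamma(X,r):=r^{1-n}\kappa(X,r),\qquad\gamma^*(X,r):=r^{1-n}\kappa^*(X,r).
\]
Both are bounded by a dimensional constant. The functions $\kappa$ and $\kappa^*$ are nondecreasing in $r$, and $\kappa$ is right continuous. A point $x\in\pom$ is \emph{(Wiener) regular} if $\int_0^1\gamma(x,r)\,dr/r=\infty$. By Kellogg's theorem, q.e.\ point of $\pom$ is regular.

The following conditions are required for all $x\in\pom$ and $0<r<\diam(\pom)$, with uniform constants. The \emph{CDC} is $\gamma(x,r)\gtrsim1$. The boundary is \emph{ADR} if $\sigma(B(x,r))\approx r^n$. The \emph{corkscrew condition} says that $B(x,r)\cap\Omega$ contains a ball of radius $c_0r$, whose center is called a corkscrew point. When we use the CDC or the corkscrew condition on its own we assume $\diam(\pom)>0$.

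The \emph{Harnack chain condition} says that any $X,X'\in\Omega$ with $\delta(X),\delta(X')\ge\rho$ and $|X-X'|\le s\rho$ are joined by a chain of at most $C(s)$ successively intersecting balls in $\Omega$, each with diameter comparable to its distance from $\pom$. A \emph{1-sided NTA domain} satisfies the corkscrew and Harnack chain conditions, and it is a \emph{1-sided CAD} if its boundary is also ADR.

The corkscrew condition makes $\pom$ porous. Hence, for some $\beta_0>0$,
\begin{equation}\label{eq:porous}
|\{Z\in\Omega\cap B(x,r):\delta(Z)\le sr\}|\lesssim s^{\beta_0}r^{n+1},\qquad 0<s<1.
\end{equation}

\subsection{Good balls}

\begin{lemma}\label{lem:good}
Let $\mu$ be a finite Borel measure on $\pom$.
\begin{enumerate}
\item[(a)] For $\mu$-a.e.\ $x$ there are arbitrarily small $r$ such that $\mu(B(x,sr))\le2s^{n+2}\mu(B(x,r))$ for all $s\ge1$. In particular, under the CDC, $\mu$-a.e.\ point is thick if $\theta$ is small in terms of $n$ and the CDC constant.
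\item[(b)] If $\mu=\H^n|_E$ and $\theta\le\theta(n)$, then $\mu$-a.e.\ point is thick. If moreover $E$ is rectifiable, then for $\mu$-a.e.\ $x$ all small balls $B(x,r)$ are good.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $\mu$-a.e.\ $x$ we have $\liminf_{r\to0}r^{-n-1}\mu(B(x,r))>0$, so that $\Phi(r)=r^{-n-2}\mu(B(x,r))\to\infty$ as $r\to0$. Choose $r\ge r_0$ with $2\Phi(r)\ge\sup_{[r_0,\infty)}\Phi$, and let $r_0\to0$.

(b) At $\mu$-a.e.\ $x$ we have $2c_n\le\limsup_{r\to0}r^{-n}\mu(B(x,r))\le C_n/2$, and the limit exists if $E$ is rectifiable. Let $E_i$ be the set of $y\in E$ with $\mu(B(y,t))\le C_nt^n$ for all $t<1/i$. Let $x$ be a $\mu$-density point of $E_i$ and let $r$ be small with $\mu(B(x,r))\ge c_nr^n$. The restriction of $\mu$ to $E_i\cap B(x,r)$ has mass $\gtrsim r^n$ and Newtonian potential $\lesssim r$, so $\kappa(x,r)\gtrsim r^{n-1}$. If $sr<1/i$ then $\mu(B(x,sr))\lesssim s^n\mu(B(x,r))$. If $sr\ge1/i$ then $\mu(\pom)\le s^{n+1}\mu(B(x,r))$, provided $r$ is small. Hence $B(x,r)$ is good.
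\end{proof}

\subsection{PDE estimates}
An elliptic operator is $L=-\dv(A\nabla)$, with $A$ real and measurable, $A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$, and $|A\xi\cdot\zeta|\le\Lambda|\xi||\zeta|$. We extend $A$ by the identity outside $\Omega$, and write $L^\top$ for the transpose. Solutions are weak solutions in $W^{1,2}_{\loc}$. We use freely the maximum principle, the Caccioppoli and Harnack inequalities, and the local boundedness of nonnegative subsolutions; see \cite[Chapter 8]{GT} and \cite{HKM}.

Let $\dot W$ be the completion of $C_c^\infty(\ree)$ for the norm $\|\nabla\cdot\|_2$, and $\dot W_0(\Omega)$ the closure of $C_c^\infty(\Omega)$ in it. We take quasicontinuous Borel representatives, so that elements of $\dot W_0(\Omega)$ vanish q.e.\ outside $\Omega$. For $\phi\in\dot W$, let $H\phi$ be the unique element of $\phi+\dot W_0(\Omega)$ which is a solution in $\Omega$. The elliptic measures $\w_L^X$, $X\in\Omega$, are the subprobability measures on $\pom$ determined by
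\[
H\phi(X)=\int\phi\,d\w_L^X,\qquad\phi\in C_c^\infty(\ree).
\]
This identity extends by approximation to bounded $\phi\in\dot W$. For bounded Borel $f$, the function $u_f(X):=\int f\,d\w_L^X$ is a bounded solution. We write $\w_L(E)=0$ if $\w_L^X(E)=0$ for all $X\in\Omega$, and $\mu\ll\w_L$ means that all such sets are $\mu$-null.

The next lemma is classical.

\begin{lemma}\label{lem:classical}
\
\begin{enumerate}
\item[(a)] Let $v\ge0$ be a bounded function in $W^{1,2}(B(Y,4r))$ which is a solution in $\Omega\cap B(Y,4r)$ and vanishes q.e.\ outside $\Omega$. Then $v$ is a subsolution in $B(Y,4r)$, and
\[
\sup_{B(Y,r)}v\le\big(1-c\gamma(Y,r)\big)\sup_{B(Y,4r)}v.
\]
\item[(b)] Let $K\subset\overline B(\xi,\rho)$ be compact. Its capacitary potential $g\in\dot W$ for $L$ is a supersolution in $\ree$ and a solution outside $K$, with $0\le g\le1$ and $g=1$ q.e.\ on $K$. Moreover,
\[
g(X)\approx\Cp(K)\,|X-\xi|^{1-n},\qquad|X-\xi|\ge2\rho.
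\]
\item[(c)] Let $p=1+\frac1{2n}$. If $w\ge0$ is a supersolution in $B(Y,4r)$, then
\[
r\Big(\fint_{B(Y,r)}|\nabla w|^p\Big)^{1/p}\lesssim\inf_{B(Y,r)}w.
\]
\end{enumerate}
\end{lemma}

Part (a) is the basic step in Maz'ya's boundary estimate, see \cite[Chapter 6]{HKM}. For (b) see \cite{LSW,GW}. Part (c) follows from H\"older's inequality, the Caccioppoli inequality $\iint_{B(Y,r)}|\nabla w|^2w^{-1-s}\lesssim_sr^{-2}\iint_{B(Y,2r)}w^{1-s}$ with small $s>0$, and the weak Harnack inequality \cite[Theorem 8.18]{GT}.

It is convenient to average the pole of the Green function. Fix a ball $B_0$ with closure in $\Omega$, let $\psi=|B_0|^{-1}\one_{B_0}$, and let $G\in\dot W_0(\Omega)$ solve $L^\top G=\psi$ in $\Omega$. Then $G$ is nonnegative, bounded, and continuous in $\Omega$, and we set $G=0$ outside $\Omega$. The measure $\w:=\iint\w_L^X\psi(X)\,dX$ has the same null sets as $\w_L^X$ for every $X$ in the component of $\Omega$ containing $B_0$. Testing the equation for $G$ with $\phi-H\phi$ gives
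\begin{equation}\label{eq:Riesz}
\iint A\nabla\phi\cdot\nabla G=\iint\psi\phi-\int\phi\,d\w,\qquad\phi\in C_c^\infty(\ree).
\end{equation}
In particular $G$ is an $L^\top$-subsolution outside $\overline{B_0}$. The following estimates are familiar in more regular settings (compare \cite{DJK,AHM3TV}). We prove them since $\Omega$ is arbitrary.

\begin{lemma}\label{lem:green}
Let $B$ be an open ball of radius $t$ with $2B\cap B_0=\emptyset$, and let $Y\in\frac12B$ with $G(Y)>0$.
\begin{enumerate}
\item[(a)] $\iint_\Omega|\nabla u|^2G\lesssim\|u\|_\infty^2$ for every bounded solution $u$.
\item[(b)] $\w(K)\lesssim\Cp(K)\sup_{2B}G$ for every compact $K\subset\overline B$. Hence $\w$-a.e.\ point is regular.
\item[(c)] $G(Y)\Cp(\frac12\overline B\setminus\Omega)\lesssim\w(B)$.
\item[(d)] For each $\lambda\in(0,1)$ there are $c_\lambda,C_\lambda>0$, depending only on $n,\Lambda,\lambda$, with
\[
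|\{Z\in B:G(Z)<c_\lambda G(Y)\}|\le\lambda|B|+C_\lambda\,t^2\,\w(B)/G(Y).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Exhaust $\Omega$ by open sets $\Omega_j\Subset\Omega$ containing $B_0$, and let $G_j$, $H_j$ be the corresponding objects. Testing $Lu=0$ with $uG_j$, and then $L^\top G_j=\psi$ with $u^2-H_j(u^2)$, we get
\[
2\iint G_j\,A\nabla u\cdot\nabla u=-\iint A\nabla(u^2)\cdot\nabla G_j=\iint\psi\,\big(H_j(u^2)-u^2\big)\le\|u\|_\infty^2.
\]
Since $G_j\to G$ in $\dot W$, Fatou's lemma gives (a).

(b) Let $\phi\in C_c^\infty(2B)$ with $\phi\ge1$ on $K$. By \eqref{eq:Riesz} and Caccioppoli's inequality,
\[
\w(K)\le\int\phi^2d\w\lesssim\|\phi\nabla G\|_2\|\nabla\phi\|_2\lesssim\|G\nabla\phi\|_2\|\nabla\phi\|_2\le\|\nabla\phi\|_2^2\sup_{2B}G.
\]
By Sobolev's inequality, the infimum of $\|\nabla\phi\|_2^2$ over such $\phi$ is $\lesssim\Cp(K)$.

(c), (d) Let $h$ solve $L^\top h=0$ in $B$ with $w:=h-G\in W_0^{1,2}(B)$. Then $w\ge0$ and $L^\top w=\w$ in $B$. Testing with smooth approximations of $\min(w,\tau)$ which take values in $[0,\tau]$, we obtain
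\[
\iint_B|\nabla\min(w,\tau)|^2\lesssim\tau\,\w(B),\qquad\tau>0.
\]
Take a smaller concentric ball $B'\supset\frac12\overline B$ with $|B\setminus B'|\le\lambda|B|$. Harnack's inequality gives $h\ge2c_\lambda G(Y)$ on $B'$. Put $\tau=c_\lambda G(Y)$. On $B'$ we have $w\ge\tau$ wherever $G<\tau$, and in particular q.e.\ outside $\Omega$. Now (c) follows from the definition of capacity, and (d) from the inequalities of Poincar\'e and Chebyshev.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The implication (b) $\Longrightarrow$ (c) is trivial. We prove (a) $\Longrightarrow$ (b) for every $\lambda\in(0,1)$, when $\theta$ and then $\varepsilon$ are small. We prove (c) $\Longrightarrow$ (a) for $\lambda$ small in terms of $n$ and $\Lambda$, and for all $\theta$ and $\varepsilon$.

\subsection{Proof of \texorpdfstring{(a) $\Longrightarrow$ (b)}{(a) implies (b)}}\label{sec:ab}

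Choose a ball $B_0$ in each component of $\Omega$, and let $(G_i,\w_i)$ be the associated pairs. For $\mu$-a.e.\ $x$ the limit
\begin{equation}\label{eq:limit}
\lim_{r\to0}\frac{\w_i(B(x,r))}{\mu(B(x,r))}
\end{equation}
exists and is finite. It is the density of the absolutely continuous part of $\w_i$ with respect to $\mu$. The set where it vanishes for all $i$ is, up to a $\mu$-null set, null for all $\w_i$. By (a), this set is $\mu$-null. On the set where \eqref{eq:limit} is at least $1/N$ we have $\mu\le N\w_i$.

We may therefore fix one pair $(G,\w)$. Let $F$ be the set of regular points $x$ at which \eqref{eq:limit} is positive and finite and $\liminf_{r\to0}r^{-n-1}\w(B(x,r))>0$. Regularity and this last property hold $\w$-a.e., so it is enough to find approach regions on $F$ with
\begin{equation}\label{eq:L2}
\int_FS_{\Gamma(x)}u(x)^2\,d\w(x)\lesssim\|u\|_\infty^2.
\end{equation}
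For a large constant $M$, to be chosen, and $x\in F$, define
\begin{gather*}
J(Z,t):=\frac1{\kappa(Z,8t)}\int_{B(Z,2t)}\Big(\frac t{|Z-y|}\Big)^nd\w(y),\\
\Gamma(x):=\{Z\in\Omega\cap B(x,1):J(Z,|Z-x|)\le MG(Z)\}.
\end{gather*}

\medskip\noindent\textbf{Step 1: proof of \eqref{eq:L2}.}
Fix $Z\in\Omega$ such that $F_Z=\{x\in F:Z\in\Gamma(x)\}$ is not empty. Pick $x_0\in F_Z$ for which $t=|Z-x_0|$ exceeds half of $\sup_{x\in F_Z}|Z-x|$. Then $F_Z\subset B(Z,2t)$, and for $x\in F_Z$,
\[
\kappa^*(x,|Z-x|)\ge\Big(\frac{|Z-x|}{10t}\Big)^n\kappa(x,10t)\ge\Big(\frac{|Z-x|}{10t}\Big)^n\kappa(Z,8t).
\]
Consequently,
\[
\int_{F_Z}\frac{d\w(x)}{\kappa^*(x,|Z-x|)}\le10^nJ(Z,t)\le10^nMG(Z).
\]
Fubini's theorem and Lemma \ref{lem:green}(a) give \eqref{eq:L2}.

It remains to show that $\Gamma(x)$ is an approach region. Fix $x\in F$ and write $m(R)=\sup_{B(x,R)}G$.

\medskip\noindent\textbf{Step 2: $\Gamma(x)$ contains most points where $G$ is large.}
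Let $R$ be small. If $R/2\le t=|Z-x|<R$, then $B(Z,2t)\subset B(x,3R)$ and $\kappa(Z,8t)\ge\kappa(x,3R)$. By Fubini's theorem and Lemma \ref{lem:green}(b),
\[
\iint_{B(x,R)\setminus B(x,R/2)}J(Z,|Z-x|)\,dZ\lesssim R^{n+1}\frac{\w(B(x,3R))}{\kappa(x,3R)}\lesssim R^{n+1}m(6R).
\]
We sum over dyadic annuli and use Chebyshev's inequality to get, for $\tau>0$,
\begin{equation}\label{eq:cheb}
\big|\{Z\in B(x,R):G(Z)\ge\tau\}\setminus\Gamma(x)\big|\le\frac{C\,m(6R)}{M\tau}\,R^{n+1}.
\end{equation}

\medskip\noindent\textbf{Step 3: points which are not thick.}
Write $r_k=2^{-k}$ and $m_k=m(r_k)$. Put $\lambda_1=8^{-n-2}\lambda$, let $c_1=c_{\lambda_1}$ be as in Lemma \ref{lem:green}(d), and fix $D\ge3$ with $2^D\ge2/c_1$. Take $k_*\ge1$ so large that, for $R\le r_{k_*}$, the ball $B(x,2R)$ misses $B_0$ and $\w(B(x,R))/\mu(B(x,R))$ is within a factor $2$ of its limit. Call $k\ge k_*+4$ a \emph{record} if
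\[
m_j\le2^{D(k-j)}m_k\qquad\text{for }k_*\le j\le k.
\]
By Lemma \ref{lem:green}(b), $m_k\gtrsim r_k^{1-n}\w(B(x,r_{k+1}))\gtrsim_xr_k^2$. Hence $2^{Dk}m_k\to\infty$, and there are infinitely many records. Let $k$ be one, and let $\eta>0$ be small in terms of $n,\Lambda,\lambda$.

\emph{Case 1: $\gamma(x,r_{k-1})\le\eta$.} Let $B=B(x,r_{k-1})$. By Lemma \ref{lem:green}(b), $\w(B)\lesssim\eta\,r_k^{n-1}m_{k-2}\lesssim\eta\,r_k^{n-1}m_k$. Apply Lemma \ref{lem:green}(d) at a point $Y\in B(x,r_k)$ with $G(Y)\ge m_k/2$. For small $\eta$ it yields
\[
|\{Z\in B:G(Z)<c_1m_k/2\}|\le2\lambda_1|B|<|B(x,r_{k+1})|.
\]
Thus $m_{k+1}\ge c_1m_k/2\ge2^{-D}m_k$, so $k+1$ is also a record. Since $m(6r_{k-1})\le16^Dm_k$, \eqref{eq:cheb} gives $|B\setminus\Gamma(x)|\le3\lambda_1|B|$ if $M$ is large. Therefore $\Gamma(x)$ fills $B(x,r)$ for $r_k\le r\le r_{k-1}$.

\emph{Case 2: $\gamma(x,r_{k-1})>\eta$.} Let $B=B(x,r_{k-2})$. Lemma \ref{lem:green}(c) gives $\w(B)\gtrsim\eta\,r_k^{n-1}m_k$. If $s\ge2$ and $8sr_k\le r_{k_*}$, then Lemma \ref{lem:green}(b) gives
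\[
\w(sB)\lesssim(sr_k)^{n-1}m(8sr_k)\lesssim s^{n-1+D}r_k^{n-1}m_k.
\]
So $\mu(sB)\le Cs^{n+D}\mu(B)$ for these $s$, with $C=C(n,\Lambda,\lambda)$. For larger $s$ we have $s^{n+D}\mu(B)\gtrsim_xr_k^{1-D}$, which exceeds $\mu(\pom)$ when $k$ is large. It follows that $B$ is good if $k$ is large and $\theta$ is small in terms of $n,\Lambda,\lambda$.

If $x$ is not thick, Case 2 occurs for only finitely many records. By induction, all large $k$ are then records in Case 1. Hence $\Gamma(x)$ fills all small balls $B(x,r)$, as required.

\medskip\noindent\textbf{Step 4: thick points.}
Let $B\ni x$ be a good ball of small radius $r$. Then $\mu(B(x,200r))\le201^{1/\theta}\mu(B(x,2r))$, and the same holds for $\w$ up to a factor $4$. Also $\kappa(x,100r)\ge\theta r^{n-1}$. Parts (c) and (b) of Lemma \ref{lem:green} give
\begin{equation}\label{eq:doubling}
m(100r)\le C_\theta\,r^{1-n}\w(B(x,2r))\le C'_\theta\,m(4r).
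\end{equation}
Let $0<\eta'\le7^{1-n}\theta$ be small in terms of $\lambda$ and $\theta$.

We first find a point where $G$ is large and the complement is small. Choose an integer $\ell$ with $(1+c\eta')^\ell>2C_\theta'$, where $c$ is as in Lemma \ref{lem:classical}(a), and put $\rho=r/(4\ell)$. Start from $Y_0\in B(x,4r)$ with $G(Y_0)\ge m(4r)/2$. As long as $\gamma(Y_j,\rho)\ge\eta'$, Lemma \ref{lem:classical}(a) provides $Y_{j+1}\in B(Y_j,4\rho)$ with $G(Y_{j+1})\ge(1+c\eta')G(Y_j)$. By \eqref{eq:doubling} this cannot be done $\ell$ times. So there is $Y\in B(x,5r)$ with
\[
G(Y)\ge m(4r)/2\qquad\text{and}\qquad\gamma(Y,\rho)<\eta'.
\]

Next we inflate the ball around $Y$. Since $\overline B\subset\overline B(Y,7r)$, we have $\gamma(Y,7r)\ge\eta'$. Let $t\in(\rho,7r]$ be the least radius larger than $\rho$ with $\gamma(Y,t)\ge\eta'$, which exists by right continuity. The ball $P=\overline B(Y,t)$ lies in $B(x,12r)\subset20B$. It is a window of $B$ if $\varepsilon\le\eta'(4\ell)^{1-n}$.

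Apply Lemma \ref{lem:green}(b) to $\overline B(Y,s)\setminus\Omega$ and let $s\uparrow t$. Together with \eqref{eq:doubling}, this gives $\w(B(Y,t))\lesssim\eta'C_\theta't^{n-1}G(Y)$. By Lemma \ref{lem:green}(d), if $\eta'$ is small then
\[
|\{Z\in P:G(Z)<c_{\lambda/4}G(Y)\}|\le\tfrac\lambda2|P|.
\]
Finally use \eqref{eq:cheb} with $R=12r$ and $\tau=c_{\lambda/4}G(Y)$, together with \eqref{eq:doubling} and $t\ge\rho$. If $M$ is large, $\Gamma(x)$ fills $P$. This completes the proof of (a) $\Longrightarrow$ (b). \qed

\subsection{A gliding hump lemma}

All our bad solutions are produced by the next lemma. The fact that $E$ is null is used only here, to give boundary data at different scales disjoint supports.

\begin{lemma}\label{lem:hump}
Let $E\subset\pom$ be compact with $\w_L(E)=0<\mu(E)$. Let $\B$ be a family of closed balls centered on $E$, such that $\mu$-a.e.\ point of $E$ is the center of arbitrarily small members. Suppose that each $B\in\B$ is given a nonempty finite list $\F_B$ of Borel functions $0\le f\le\one_B$ and, for each bounded solution $u$, a Borel set $Z_B(u)\subset B\cap\pom$. Assume that:
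\begin{enumerate}
\item[(i)] $\mu(Z_B(u))\le\liminf_j\mu(Z_B(u_j))$ whenever $\nabla u_j\to\nabla u$ in $L^2_{\loc}(\Omega)$;
\item[(ii)] for some $c>0$, all $B\in\B$, and all bounded solutions $v$,
\[
\frac1{\#\F_B}\sum_{f\in\F_B}\mu\big(Z_B(v+u_f)\big)\ge c\,\mu(B).
\]
\end{enumerate}
Then there are a Borel function $0\le f\le1$ and a set $E'\subset E$ with $\mu(E')>0$ such that each point of $E'$ belongs to $Z_B(u_f)$ for arbitrarily small $B\in\B$. We may take $f$ to vanish outside any given neighborhood of $E$. If all the lists consist of characteristic functions, then $f$ is a characteristic function.
\end{lemma}

\begin{proof}
We construct open sets $O_1\supset O_2\supset\dots\supset E$ and Borel functions $0\le f_1\le f_2\le\dots\le1$ with $f_j=0$ on $O_j$. Let $O_1$ be the given neighborhood and $f_1=0$.

Given $O_j$ and $f_j$, the Vitali covering theorem provides a finite disjoint family $\B_j\subset\B$ of balls contained in $O_j$, with radii less than $1/j$ and total measure at least $\mu(E)/2$. Choose $f_B\in\F_B$, $B\in\B_j$, independently and uniformly at random, and set $g_j=f_j+\sum_Bf_B$. Then $0\le g_j\le1$. By (ii), applied conditionally on the other choices, the expectation of $\sum_{B\in\B_j}\mu(Z_B(u_{g_j}))$ is at least $c\mu(E)/2$. Fix a choice for which the sum is at least this large.

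We claim that there is an open set $O_{j+1}$, with $E\subset O_{j+1}\subset O_j$, such that
\begin{equation}\label{eq:stable}
\sum_{B\in\B_j}\mu(Z_B(u_g))>c\mu(E)/4
\end{equation}
for every Borel function $0\le g\le1$ which agrees with $g_j$ outside $O_{j+1}$. Otherwise \eqref{eq:stable} fails for functions $g^{(i)}$ which agree with $g_j$ outside $U_i=\{\dist(\cdot,E)<1/i\}$, for all large $i$. But $|u_{g^{(i)}}(X)-u_{g_j}(X)|\le\w_L^X(U_i)\to0$ for each $X$. By dominated convergence and Caccioppoli's inequality, the gradients converge in $L^2_{\loc}(\Omega)$. This contradicts (i).

Put $f_{j+1}=g_j\one_{\ree\setminus O_{j+1}}$ and $f=\lim_jf_j$. Then $f=g_j$ outside $O_{j+1}$, so \eqref{eq:stable} holds with $g=f$ for every $j$. The set $E'=\limsup_j\bigcup_{B\in\B_j}Z_B(u_f)$ has measure at least $c\mu(E)/4$. It is contained in $E$ because $E$ is closed.
\end{proof}

\subsection{Proof of \texorpdfstring{(c) $\Longrightarrow$ (a)}{(c) implies (a)}}

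We treat thick points and the remaining points separately.

\begin{lemma}\label{lem:test}
There is $\lambda_0=\lambda_0(n,\Lambda)>0$, and there are $K\ge2$, $N\in\mathbb N$, $c_2>0$ depending also on $\varepsilon$, with the following property. For every good ball $B$ of radius $r$ there are Borel functions $0\le f_l\le\one_{KB}$, $1\le l\le N$, such that the set
\[
T:=\big\{Y\in20B\cap\Omega:\ r\max_l|\nabla u_{f_l}(Y)|\ge c_2\big\}
\]
satisfies $|(P\cap\Omega)\setminus T|\le(1-3\lambda_0)|P|$ for every window $P$ of $B$.

If $L=-\Delta$ and $b>0$, we may instead arrange that $|(20B\cap\Omega)\setminus T|\le br^{n+1}$, with $K,N,c_2$ depending on $n,\theta,b$.
\end{lemma}

\begin{proof}
By scaling, let $r=1$. Every window has radius at least some $t_0=t_0(n,\varepsilon)>0$. Let $\beta\le1/8$ be small in terms of $n$ and $\Lambda$. Cover $20B$ by $N$ closed cubes $Q_l$ which meet it and have diameter at most $\beta t_0/4$. Let $g_l$ be the capacitary potential of $Q_l\setminus\Omega$.

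Let $P$ be a window, of radius $t$. By subadditivity, some $Q_l$ which meets $P$ has $\Cp(Q_l\setminus\Omega)\ge\varepsilon/N$. Take $\xi\in Q_l\cap P$ and put $a=t^{1-n}\Cp(Q_l\setminus\Omega)$. By Lemma \ref{lem:classical}(b),
\[
g_l(X)\approx a\,(t/|X-\xi|)^{n-1},\qquad|X-\xi|\ge\beta t/2.
\]
Let $e$ be a unit vector pointing from $\xi$ to the center of $P$, arbitrary if $\xi$ is the center. Then $B(\xi+se,s)\subset P$ for $0<s\le t/2$. So the convex hull $U$ of
\[
B'=B(\xi+2\beta te,\beta t)\qquad\text{and}\qquad B''=B(\xi+\tfrac t2e,\beta t)
\]
lies in $P$, at distance at least $\beta t$ from $\xi$. We fix $\beta$ so small that $\inf_{B'}g_l-\sup_{B''}g_l\ge a$. Integration along segments parallel to $e$ gives $\iint_U|\nabla g_l|\gtrsim at^n$, while Caccioppoli's inequality gives $\iint_U|\nabla g_l|^2\lesssim a^2t^{n-1}$. The constants here depend only on $n$ and $\Lambda$. By the Cauchy--Schwarz inequality there are $c,\lambda_0>0$, with the same dependence, such that $|\nabla g_l|\ge ca/t$ on a subset of $P$ of measure at least $4\lambda_0|P|$. Moreover $ca/t\ge2c_2$ for a suitable $c_2=c_2(n,\Lambda,\varepsilon)$.

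It remains to localize the boundary values of $g_l$. Let $\chi\in C_c^\infty(KB)$ with $0\le\chi\le1$ and $\chi=1$ on $\frac K2B$, and put $f_l=\chi g_l$. Since $Hg_l=g_l$, we have $u_{f_l}=g_l-h_l$ in $\Omega$, where $h_l=H((1-\chi)g_l)$. For large $K$, the maximum principle gives $0\le h_l\lesssim K^{1-n}$. By Lemma \ref{lem:classical}(a), $h_l$ is a subsolution in $40B$, so $\iint_{20B}|\nabla h_l|^2\lesssim K^{2-2n}$. If $K$ is large, $|\nabla h_l|\le c_2$ on $20B$ outside a set of measure at most $\lambda_0|P|$. This proves the first assertion.

For the Laplacian, use cubes of diameter $\rho$, small in terms of $b$. Some $Q_l$ has $\Cp(Q_l\setminus\Omega)\ge\theta/N$; take $\xi\in Q_l$. Now $g_l$ is the Newtonian potential of a positive measure on $Q_l$. Differentiating in the direction of $X-\xi$ gives $|\nabla g_l(X)|\gtrsim(\theta/N)|X-\xi|^{-n}$ for $|X-\xi|\ge2\rho$. The same localization finishes the proof.
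\end{proof}

\begin{proposition}\label{prop:thick}
Let $\lambda\le\lambda_0$, and let $E$ be a compact set of thick points with $\w_L(E)=0<\mu(E)$. There are a bounded solution $u$ and $E'\subset E$ with $\mu(E')>0$ such that
\begin{equation}\label{eq:diverge}
\iint_\Gamma|\nabla u(Y)|^2\,|Y-y|^{1-n}\,dY=\infty
\end{equation}
for every $y\in E'$ and every approach region $\Gamma$ at $y$. If $L=-\Delta$ and $a>0$, we may instead arrange \eqref{eq:diverge} for every measurable $\Gamma\subset\Omega$ with $|\Gamma\cap B(y,r)|\ge ar^{n+1}$ for all small $r$.
\end{proposition}

\begin{proof}
Fix $b>0$ such that $br^{n+1}\le\lambda_0|P|$ for every window $P$ of a ball of radius $r$. For $x\in E$ and a good ball $B\ni x$ of radius $r$, let $\widehat B=\overline B(x,(K+1)r)$. Then $KB\subset\widehat B$ and $\mu(\widehat B)\le(K+3)^{1/\theta}\mu(B)$. Let $\B$ be the family of these balls $\widehat B$, with one choice of $B$ for each.

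Let $f_l$ and $T$ be as in Lemma \ref{lem:test}. Take an integer $\ell\ge2|B(0,20)|/b$, and put $\tau=c_2/(3N\ell)$. Let $\F_{\widehat B}$ be the list of functions
\[
f=\frac1N\sum_{l=1}^Nt_lf_l,\qquad t_1,\dots,t_N\in\Big\{\frac1\ell,\frac2\ell,\dots,1\Big\}.
\]
Say that $u$ is \emph{active} on $B$ if
\[
|\{Y\in T:r|\nabla u(Y)|\le\tau\}|<br^{n+1}.
\]
Set $Z_{\widehat B}(u)=B\cap\pom$ if $u$ is active on $B$, and $Z_{\widehat B}(u)=\emptyset$ otherwise. Being active is an open condition for the convergence of gradients in measure. This gives (i) of Lemma \ref{lem:hump}.

To check (ii), fix $v$ and $Y\in T$, and pick $l$ with $r|\nabla u_{f_l}(Y)|\ge c_2$. When $t_l$ varies and the other coefficients are fixed, the $\ell$ vectors $r\nabla(v+u_f)(Y)$ are at mutual distance at least $3\tau$. At most one of them has length $\le\tau$. Thus the average over $f$ of $|\{Y\in T:r|\nabla(v+u_f)(Y)|\le\tau\}|$ is at most $|T|/\ell\le br^{n+1}/2$. So $v+u_f$ is active for at least half of the list, and (ii) follows.

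Lemma \ref{lem:hump} gives $u$ and $E'$ such that each $y\in E'$ lies in arbitrarily small good balls $B$ on which $u$ is active. Let $\Gamma$ be an approach region at $y$. For small such $B$ it fills a window $P$, and then $|\Gamma\cap P\cap T|\ge2\lambda_0|P|$ by Lemma \ref{lem:test}. Hence $r|\nabla u|>\tau$ on a subset of $\Gamma\cap B(y,21r)$ of measure at least $br^{n+1}$. The integral in \eqref{eq:diverge} over $\Gamma\cap B(y,21r)$ is therefore bounded below for arbitrarily small $r$, and the whole integral diverges.

For the last assertion take $b=a/4$, and use the second part of Lemma \ref{lem:test} to get $|\Gamma\cap B(y,r)\cap T|\ge3br^{n+1}$.
\end{proof}

At other points a solution may vary very little at each single scale. The substitute is a block of scales over which the Wiener sum has size about $1$.

\begin{lemma}\label{lem:wiener}
Let $x\in\pom$ and $r>0$. Take $\phi\in C_c^\infty(B(x,3r))$ with $0\le\phi\le1$, $\phi=1$ on $B(x,2r)$, and $|\nabla\phi|\lesssim1/r$, and put $w=H\phi$. Let $y\in B(x,r)\cap\pom$ be regular, and write $r_k=2^{-k}r$ and $B_k=B(y,r_k)$ for $k\in\mathbb Z$. Then $w(X)\lesssim(r/|X-y|)^{n-1}$, and there is $k_1\ge2$ such that $w\ge3/4$ in $B_{k_1}$ and
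\begin{equation}\label{eq:wiener}
\sum_{k=-j}^{k_1}\gamma^*(y,r_k)\lesssim1+j\quad(j\ge0),\qquad\sum_{k\in\mathbb Z}r_k\Big(\fint_{B_k}|\nabla w|^p\Big)^{1/p}\lesssim1.
\end{equation}
The constants depend only on $n$ and $\Lambda$.
\end{lemma}

\begin{proof}
The pointwise bound follows by comparison with the capacitary potential of $\overline B(x,3r)$.

Let $M_k=\sup_{B_k}(1-w)$ and $\gamma_k=\gamma(y,r_k)$. Lemma \ref{lem:classical}(a) applies to $1-w$ and gives $M_k\le(1-c\gamma_k)M_{k-2}$ for $k\ge2$. Hence
\[
M_k^2\le M_kM_{k-1}\le\exp\Big(-c\sum_{i=2}^k\gamma_i\Big).
\]
Since $y$ is regular, there is a first $k_1\ge2$ for which the right side is at most $1/16$. Then $M_{k_1}\le1/4$ and $\sum_{i=2}^{k_1}\gamma_i\lesssim1$. As $\gamma^*(y,r_k)\lesssim\sum_{i\le k}2^{i-k}\gamma_i$, the first estimate in \eqref{eq:wiener} follows.

For $k\ge2$, apply Lemma \ref{lem:classical}(c) to the nonnegative supersolution $M_{k-2}-(1-w)$ in $B_{k-2}$. The $k$-th term of the second sum is $\lesssim M_{k-2}-M_k$, and these terms telescope. For $k\le1$, the bound $\|\nabla w\|_2^2\lesssim r^{n-1}$ shows that the $k$-th term is $\lesssim(r/r_k)^{(n-1)/2}$.
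\end{proof}

\begin{proposition}\label{prop:thin}
Suppose that $\lambda$ is small in terms of $n$ and $\Lambda$, and that $\mu$-a.e.\ point is regular. Let $E\subset\pom$ be compact with $\w_L(E)=0<\mu(E)$. There are a bounded solution $u$ and $E'\subset E$ with $\mu(E')>0$ such that $S_\Gamma u(y)=\infty$ whenever $y\in E'$ and $\Gamma$ fills all small balls $B(y,r)$.
\end{proposition}

\begin{proof}
Let $\B$ consist of the balls $B=\overline B(x,3r)$ with $x\in E$ and $\mu(B)\le2\cdot4^{n+2}\mu(B(x,r))$. By Lemma \ref{lem:good}(a), $\mu$-a.e.\ point of $E$ is the center of arbitrarily small members. For such $B$ we use the notation of Lemma \ref{lem:wiener}, and take $\F_B=\{0,\phi\}$.

For regular $y\in B(x,r)\cap\pom$, write $A_k=B_k\setminus B_{k+1}$. Fix $j=j(n,\Lambda)$ such that $w\le1/4$ on $A_{-j}$. For a solution $u$, let $q_k(u)\in[0,\infty]$ be the infimum of those $t\ge0$ for which
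\[
\big|\{Y\in A_k:\ Y\notin\Omega\ \text{ or }\ r_k|\nabla u(Y)|>t\}\big|\le2\lambda|B_k|,
\]
and set
\[
\mathcal N_r(u,y):=\sum_{k\ge-j}\frac{q_k(u)^2}{\gamma^*(y,r_k)}.
\]
This is a Borel function of $y$. It is lower semicontinuous in $u$, since $q_k(u)>t$ means that the displayed measure exceeds $2\lambda|B_k|$.

We claim that there is $c_3>0$ such that, for every solution $v$,
\begin{equation}\label{eq:max}
\max\{\mathcal N_r(v,y),\,\mathcal N_r(v+w,y)\}>c_3.
\end{equation}
The averages of $w$ on $A_{-j}$ and $A_{k_1}$ differ by at least $1/2$. Poincar\'e's inequality on the annuli $A_k\cup A_{k+1}$ then gives
\[
1\lesssim\sum_{k=-j}^{k_1}r_k^{-n}\iint_{A_k}|\nabla w|.
\]
On $A_k$ we have $r_k|\nabla w|\le q_k(v)+q_k(v+w)$ outside a set of measure at most $4\lambda|B_k|$. We use H\"older's inequality on that set. By the second estimate in \eqref{eq:wiener},
\[
1\le C\sum_{k=-j}^{k_1}\big(q_k(v)+q_k(v+w)\big)+C\lambda^{1-1/p},
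\]
with $C=C(n,\Lambda)$. The last term is at most $1/2$ for small $\lambda$. The Cauchy--Schwarz inequality and the first estimate in \eqref{eq:wiener} now give \eqref{eq:max}.

Let $Z_B(u)$ be the set of regular $y\in B(x,r)\cap\pom$ with $\mathcal N_r(u,y)>c_3$. Condition (i) of Lemma \ref{lem:hump} follows from Fatou's lemma, and (ii) from \eqref{eq:max}. We obtain $u$ and $E'$ such that, for each $y\in E'$, $\mathcal N_r(u,y)>c_3$ for arbitrarily small $r$.

If $\Gamma$ fills $B_k$ and $t<q_k(u)$, then $r_k|\nabla u|>t$ on a subset of $\Gamma\cap A_k$ of measure at least $\lambda|B_k|$. Hence $q_k(u)^2\lesssim r_k^{1-n}\iint_{\Gamma\cap A_k}|\nabla u|^2$. If $\Gamma$ fills all small balls centered at $y$, the monotonicity of $\kappa^*$ therefore gives
\[
\mathcal N_r(u,y)\lesssim S_{\Gamma\cap B(y,2^jr)}u(y)^2\qquad\text{for small }r.
\]
The right side would tend to $0$ with $r$ if $S_\Gamma u(y)$ were finite.
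\end{proof}

Now assume (c). Then $\mu$-a.e.\ point has an approach region, and so is regular. The thick points form a $G_\delta$ set. If (a) fails, there is thus a compact set $E$ with $\w_L(E)=0<\mu(E)$ in which either every point is thick or no point is. In the first case Proposition \ref{prop:thick} contradicts (c), because $\kappa^*(y,t)\lesssim t^{n-1}$. In the second case Proposition \ref{prop:thin} does.

The last assertions of Theorem \ref{thm:main} follow from the same inequality $\kappa^*(y,t)\lesssim t^{n-1}$, from \eqref{eq:diverge}, and from Lemma \ref{lem:good}(b). \qed

\section{Proof of Theorems \ref{thm:NTA}, \ref{thm:classical}, and \ref{thm:harmonic}}\label{sec:cones}

For $0<r<r'$, the set $\Gamma_\alpha^{r'}(x)\setminus\Gamma_\alpha^r(x)$ is relatively compact in $\Omega$. So the finiteness of $S_\alpha^ru(x)$ does not depend on $r$, and neither does that of $\SS_\alpha^ru(x)$ when $x$ is regular.

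\begin{proof}[Proof of Theorem \ref{thm:NTA}]
If $\pom$ is a single point, it is irregular and $\w_L=0$, so there is nothing to prove. The implications (b) $\Longrightarrow$ (c) $\Longrightarrow$ (d) are clear.

We prove (a) $\Longrightarrow$ (b) for every $\alpha>0$. Let $G,\w$ be as in Lemma \ref{lem:green}. Let $Y\in\Omega$ with $\delta(Y)$ small, and put $R=(3+\alpha)\delta(Y)$. We need the Carleson estimate
\begin{equation}\label{eq:carleson}
\sup_{B(Y,R)}G\lesssim G(Y).
\end{equation}
It requires no capacity condition, by an argument going back to Domar (see \cite{AHL}). Chaining corkscrew points and using Harnack's inequality, we find $\nu>0$ such that $G(Z)\lesssim(R/\delta(Z))^\nu G(Y)$ for $Z\in\Omega\cap B(Y,2R)$. By \eqref{eq:porous}, $\fint_{B(Y,2R)}G^q\lesssim G(Y)^q$ for $q=\beta_0/(2\nu)$. Since $G$ is a nonnegative subsolution in $B(Y,2R)$, local boundedness with exponent $q$ gives \eqref{eq:carleson}.

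Cover $B(Y,(1+\alpha)\delta(Y))$ by a bounded number of closed balls $B_i$ of radius $\delta(Y)/2$ which meet it. If $x\in B_i$, then $\kappa(x,\delta(Y))\ge\Cp(B_i\setminus\Omega)$. By Lemma \ref{lem:green}(b) and \eqref{eq:carleson}, for small $r$,
\[
\int_{\{x:\,Y\in\Gamma_\alpha^r(x)\}}\frac{d\w(x)}{\kappa(x,\delta(Y))}\le\sum_{i:\,\w(B_i)>0}\frac{\w(B_i)}{\Cp(B_i\setminus\Omega)}\lesssim G(Y).
\]
Fubini's theorem and Lemma \ref{lem:green}(a) yield $\|\SS_\alpha^ru\|_{L^2(\w)}\lesssim\|u\|_\infty$. Since $\w$-a.e.\ point is regular, (b) holds with $F_N=\{d\mu/d\w\le N\}$.

To prove (d) $\Longrightarrow$ (a), suppose that $E$ is compact with $\w_L(E)=0<\mu(E)$, and replace $\mu$ by $\mu|_E$. Let $\B$ consist of the small members of the family in the proof of Proposition \ref{prop:thin}. For $B=\overline B(x,3r)\in\B$ take $\F_B=\{0,\one_B\}$, and write $u_B=u_{\one_B}$.

Let $y\in B(x,r)\cap\pom$ be regular. The solution $u_B$ lies between the functions $w$ of Lemma \ref{lem:wiener} for the radii $r$ and $2r$. Let $X_k$ be a corkscrew point for $B(y,r_k)$. Then $u_B(X_{k_1})\ge3/4$, and $u_B(X_{-j})\le1/4$ for a fixed large $j$.

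Join $X_k$ to $X_{k+1}$ by a Harnack chain, and let $U_k$ be the union of its balls, slightly dilated. On $U_k$ we have $\delta(Y)\approx|Y-y|\approx r_k$, with constants depending only on the 1-sided NTA constants. This determines $\alpha_0$ so that $\bigcup_{k\ge-j}U_k\subset\Gamma_\alpha^{Kr}(y)$ for $\alpha\ge\alpha_0$ and a fixed $K$. The sets $U_k$ have bounded overlap, and $\kappa(y,\delta(Y))\lesssim\kappa^*(y,r_k)$ on $U_k$. Local boundedness and Poincar\'e's inequality give
\[
|u_B(X_k)-u_B(X_{k+1})|\lesssim\gamma^*(y,r_k)^{1/2}\bigg(\iint_{U_k}\frac{|\nabla u_B(Y)|^2}{\kappa(y,\delta(Y))}\,dY\bigg)^{1/2}.
\]
Sum over $-j\le k<k_1$, and use the Cauchy--Schwarz inequality and \eqref{eq:wiener}. We obtain $\SS_\alpha^{Kr}u_B(y)>2c_4$ for a uniform constant $c_4>0$.

Let $Z_B(u)$ be the set of regular $y\in B(x,r)\cap\pom$ with $\SS_\alpha^{Kr}u(y)>c_4$. By the triangle inequality, $Z_B(v)\cup Z_B(v+u_B)$ contains every regular point of $B(x,r)\cap\pom$. This gives (ii) of Lemma \ref{lem:hump}, and (i) follows from Fatou's lemma. We obtain a Borel set $F$, contained in any prescribed neighborhood of $E$, such that for $u=u_{\one_F}$ the quantity $\SS_\alpha^su(y)$ does not tend to $0$ with $s$, for all $y$ in a subset of $E$ of positive measure. At such $y$ it is infinite for every $s>0$, contrary to (d).
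\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classical}]
Suppose that $\mu\not\ll\w_L$, and restrict $\mu$ to a compact $\w_L$-null set of positive measure. By Lemma \ref{lem:good} we can fix $\theta$ so that $\mu$-a.e.\ point is thick. Take $\lambda=\lambda_0$. Since $\delta(Y)\le|Y-x|$, Proposition \ref{prop:thick} will give a bounded solution with infinite square function on a set of positive measure, once we show that $\Gamma_\alpha^r(x)$ is an approach region at each thick point $x$ for suitable $\varepsilon$ and large $\alpha$.

Let $B\ni x$ be a good ball of small radius $s$, and let $Y$ be a corkscrew point for $B(x,s)$. Let $0<\eta\le3^{1-n}\theta$, and let $t$ be the least radius with $\gamma(Y,t)\ge\eta$. Then $c_0s\le t\le3s$. So $P=\overline B(Y,t)\subset B(x,4s)$ is a window of $B$ for $\varepsilon=\eta c_0^{n-1}$.

The inequality $|K|\lesssim\Cp(K)^{(n+1)/(n-1)}$, applied to $\overline B(Y,t')\setminus\Omega$ with $t'\uparrow t$, gives $|P\setminus\Omega|\le\lambda|P|/2$ if $\eta$ is small. The points of $P\cap\Omega$ outside the cone satisfy $\delta\le4s/(1+\alpha)$. By \eqref{eq:porous} they have measure at most $\lambda|P|/2$ if $\alpha$ is large. Thus the cone fills $P$.

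The converse follows from (a) $\Longrightarrow$ (c) in Theorem \ref{thm:NTA}, which we proved for all $\alpha>0$, because $S_\alpha^r\lesssim\SS_\alpha^r$.

Finally, let $\pom$ be ADR. We recall the standard argument that the $\sigma$-a.e.\ finiteness of $S_\alpha^ru$ implies that of $S_{\alpha'}^ru$ for any $\alpha'>\alpha>0$. Let $F$ be a bounded set on which $S_\alpha^ru$ is bounded, and let $F'\subset F$ be a set on which the density of $F$ tends to $1$ uniformly. Let $s$ be small, $x\in F'$, and $Y\in\Gamma_{\alpha'}^s(x)$, and let $\hat y\in\pom$ be a nearest point to $Y$. Then $\sigma(F\cap B(\hat y,\alpha\delta(Y)))\gtrsim\delta(Y)^n$, and $Y\in\Gamma_\alpha^r(y)$ for every $y$ in this set. By Fubini's theorem, $\int_{F'}(S_{\alpha'}^su)^2d\sigma\lesssim\int_F(S_\alpha^ru)^2d\sigma<\infty$. Countably many such sets $F'$ cover almost all of $\pom$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:harmonic}]
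We use \cite[Theorem 1.1(b)]{AHM3TV}: if $\Omega$ is a domain, $E\subset\pom$, $\H^n(E)<\infty$, and $\H^n|_E\ll\w$, then $E$ is rectifiable. It applies to disconnected open sets as well, after splitting $E$ among the components by means of \eqref{eq:limit}.

(i) Let $\mu=\H^n|_E$. If $\mu\ll\w$, then $E$ is rectifiable. By Lemma \ref{lem:good}(b), for $\mu$-a.e.\ $x$ all small balls $B(x,r)$ are good. The regions of Theorem \ref{thm:main} then satisfy $|\Gamma\cap B(x,20r)|\gtrsim r^{n+1}$ for small $r$, with a dimensional constant. This proves one implication. The other follows from Lemma \ref{lem:good}(b) and the last assertion of Proposition \ref{prop:thick}.

(ii) If the square functions are finite, then $\sigma\ll\w$ by Theorem \ref{thm:classical}, and $\pom$ is rectifiable.

Conversely, let $\pom$ be rectifiable and let $u$ be bounded and harmonic. We approximate by Lipschitz domains, much as in \cite{ABoHM}. It suffices to work on $\Sigma\cap\pom$, where $\Sigma=\{(z,\varphi(z))\}$ is a Lipschitz graph in suitable coordinates. Write $d=\dist(\cdot,\Sigma)$. At a.e.\ $x\in\Sigma\cap\pom$, both $\pom\setminus\Sigma$ and $\Sigma\setminus\pom$ have zero density. Since $\pom$ and $\Sigma$ are ADR, it follows that
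\begin{equation}\label{eq:tangent}
|\delta(Y)-d(Y)|=o(|Y-x|)\qquad\text{as }Y\to x\text{ in }\ree.
\end{equation}
By Egorov's theorem we may restrict to a compact set $F$, of diameter as small as we please, on which \eqref{eq:tangent} is uniform.

Let $F'$ be the projection of $F$ to $\R^n$, let $\beta=1/(4+4\alpha)$, and put $\varphi^\pm=\varphi\pm\beta\dist(\cdot,F')$. Points $Y$ above the graph of $\varphi^+$ or below that of $\varphi^-$ satisfy $d(Y)\gtrsim\dist(Y,F)>0$. By \eqref{eq:tangent}, those close to $F$ do not lie on $\pom$. So the parts $D^+$ and $D^-$ of a suitable small cylinder around $F$ which lie above $\varphi^+$ and below $\varphi^-$ are bounded Lipschitz domains that miss $\pom$. The function $u\one_\Omega$ is bounded and harmonic in both, and $F\subset\partial D^\pm$.

If $x\in F$ and $Y=(z,t)\in\Gamma_\alpha^r(x)$ is close to $x$, then \eqref{eq:tangent} gives
\[
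|t-\varphi(z)|\ge d(Y)\ge2\beta|Y-x|\ge2\beta\dist(z,F').
\]
Hence $Y$ lies in $D^+$ or $D^-$, at distance $\approx|Y-x|\approx\delta(Y)$ from its boundary. By Dahlberg's theorem \cite{D}, surface measure is absolutely continuous with respect to harmonic measure in $D^\pm$. Theorem \ref{thm:classical} in $D^\pm$ now gives $S_\alpha^ru<\infty$ a.e.\ on $F$.
\end{proof}

\appendix

\section{Construction of Examples 1 and 2}\label{app}

\subsection{Full cones cannot be used without the Harnack chain condition}
Let $\Omega=\ree\setminus\{(z,0):|z|\ge1\}$. This is a corkscrew domain with ADR boundary. Take $L=-\Delta$ in the upper half-space. In the lower half-space take an operator whose elliptic measure $\w_-$, relative to that half-space, is singular with respect to Lebesgue measure. Such operators are constructed in \cite{CFK,MM}; one may add dummy variables to the planar examples. For $X$ in the upper half-space, $\w_L^X$ dominates the harmonic measure of that half-space on $\pom$. Hence $\sigma\ll\w_L$.

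Choose a compact set $E\subset\{(z,0):|z|>4\}$ with $\w_-(E)=0<\sigma(E)$. The proof of Theorem \ref{thm:NTA} gives $F\subset\{(z,0):|z|>3\}$ such that $v(X)=\w_-^X(F)$ has infinite conical square function, for large $\alpha$, on a subset of $E$ of positive measure. Extend $v$ by zero to the upper half-space. Then $v\in W^{1,2}(B(0,2))$, and $v$ is a solution off the hyperplane.

Let $\chi\in C_c^\infty(B(0,2))$ equal $1$ near $\overline B(0,1)$. For $\phi\in C_c^\infty(\Omega)$,
\[
\Big|\iint A\nabla v\cdot\nabla\phi\Big|=\Big|\iint A\nabla v\cdot\nabla(\chi\phi)\Big|\le C_v\|\nabla\phi\|_2.
\]
By the Lax--Milgram theorem there is $w\in\dot W_0(\Omega)$ such that $u=v+w$ is a solution in $\Omega$. The subsolution $(|u|-1)_+$ is at most $|w|$. In the sets $\Omega_j$ of an exhaustion it is therefore at most $H_j|w|$, which tends to $0$ because $|w|\in\dot W_0(\Omega)$. Thus $|u|\le1$. Finally $\int(S_\alpha^1w)^2d\sigma\lesssim\iint|\nabla w|^2<\infty$. So $S_\alpha^1u=\infty$ on a set of positive surface measure.

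\subsection{The capacity and the regularity in Theorem \ref{thm:NTA} are needed}
Let $a_k=k^{-1}$ or $a_k=k^{-2}$, and let $e$ be a unit vector. Put $\rho_k=2^{-k}a_k^{1/(n-1)}$ and $B_k=B(2^{-k}e,\rho_k)$. For $k_0$ so large that $\rho_k\le2^{-k}/100$ when $k\ge k_0$, the set
\[
\Omega=\ree\setminus\Big(\{0\}\cup\bigcup_{k\ge k_0}\overline{B_k}\Big)
\]
is a 1-sided NTA domain, and $\gamma(0,2^{-j})\approx a_j$ for large $j$. The Dirac mass $\mu$ at $0$ is singular with respect to harmonic measure.

Let $u$ be harmonic with $|u|\le1$. Take standard cutoffs $\chi_k$ equal to $1$ on $2B_k$ and supported in $3B_k$, and set $\tilde u=(1-\sum_k\chi_k)u$. The origin is removable for this bounded function. So $\Delta\tilde u$ is an integrable function carried by the balls $3B_k$, and $\iint_{3B_k}|\Delta\tilde u|\lesssim\rho_k^{n-1}$. Up to an entire harmonic function, $\tilde u$ is a Newtonian potential of this density. If $Y\in\Gamma_\alpha^1(0)$ and $|Y|\approx2^{-j}$ with $j$ large, then $\dist(Y,3B_k)\gtrsim2^{-j}+2^{-k}$ for all $k$. Therefore
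\[
|\nabla u(Y)|\lesssim1+\sum_k\frac{\rho_k^{n-1}}{(2^{-j}+2^{-k})^n}\lesssim2^ja_j.
\]
It follows that, for small $r$,
\[
S_\alpha^ru(0)^2\lesssim\sum_ja_j^2,\qquad\SS_\alpha^ru(0)^2\lesssim\sum_ja_j.
\]

For $a_k=k^{-1}$, every boundary point is regular and $S_\alpha^ru(0)<\infty$ for all bounded harmonic $u$ and all $\alpha$. This is Example 2. For $a_k=k^{-2}$, the origin is irregular and even $\SS_\alpha^ru(0)$ is always finite. So the regularity requirement cannot be omitted from Theorem \ref{thm:NTA}.

\begin{thebibliography}{AHM3TV}

\bibitem[AHL]{AHL} H. Aikawa, K. Hirata, and T. Lundh, \emph{Martin boundary points of a John domain and unions of convex sets}, J. Math. Soc. Japan \textbf{58} (2006), 247--274.

\bibitem[ABoHM]{ABoHM} M. Akman, S. Bortz, S. Hofmann, and J.M. Martell, \emph{Rectifiability, interior approximation and harmonic measure}, Ark. Mat. \textbf{57} (2019), 1--22.

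\bibitem[AGMT]{AGMT} J. Azzam, J. Garnett, M. Mourgoglou, and X. Tolsa, \emph{Uniform rectifiability, elliptic measure, square functions, and $\varepsilon$-approximability via an ACF monotonicity formula}, Int. Math. Res. Not. (2023).

\bibitem[AHM3TV]{AHM3TV} J. Azzam, S. Hofmann, J.M. Martell, S. Mayboroda, M. Mourgoglou, X. Tolsa, and A. Volberg, \emph{Rectifiability of harmonic measure}, Geom. Funct. Anal. \textbf{26} (2016), 703--728.

\bibitem[CFK]{CFK} L. Caffarelli, E. Fabes, and C. Kenig, \emph{Completely singular elliptic-harmonic measures}, Indiana Univ. Math. J. \textbf{30} (1981), 917--924.

\bibitem[CDMT]{CDMT} M. Cao, \'O. Dom\'inguez, J.M. Martell, and P. Tradacete, \emph{On the $A_\infty$ condition for elliptic operators in 1-sided NTA domains satisfying the capacity density condition}, arXiv:2101.06064.

\bibitem[CHM]{CHM} M. Cao, P. Hidalgo-Palencia, and J.M. Martell, \emph{Carleson measure estimates, corona decompositions, and perturbation of elliptic operators without connectivity}, arXiv:2202.06363.

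\bibitem[CMO]{CMO} M. Cao, J.M. Martell, and A. Olivo, \emph{Elliptic measures and square function estimates on 1-sided chord-arc domains}, arXiv:2007.06992.

\bibitem[CY]{CY} M. Cao and K. Yabuta, \emph{Absolute continuity of degenerate elliptic measure}, arXiv:2109.04860.

\bibitem[CHMT]{CHMT} J. Cavero, S. Hofmann, J.M. Martell, and T. Toro, \emph{Perturbations of elliptic operators in 1-sided chord-arc domains. Part II: Non-symmetric operators and Carleson measure estimates}, Trans. Amer. Math. Soc. \textbf{373} (2020), 7901--7935.

\bibitem[D]{D} B. Dahlberg, \emph{Estimates of harmonic measure}, Arch. Rational Mech. Anal. \textbf{65} (1977), 275--288.

\bibitem[DJK]{DJK} B. Dahlberg, D. Jerison, and C. Kenig, \emph{Area integral estimates for elliptic differential operators with nonsmooth coefficients}, Ark. Mat. \textbf{22} (1984), 97--108.

\bibitem[G]{G} J. Garnett, \emph{Carleson measure estimates and $\varepsilon$-approximation of bounded harmonic functions, without Ahlfors regularity assumptions}, arXiv:2006.10682.

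\bibitem[GMT]{GMT} J. Garnett, M. Mourgoglou, and X. Tolsa, \emph{Uniform rectifiability from Carleson measure estimates and $\varepsilon$-approximability of bounded harmonic functions}, Duke Math. J. \textbf{167} (2018), 1473--1524.

\bibitem[GT]{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem[GW]{GW} M. Gr\"uter and K.-O. Widman, \emph{The Green function for uniformly elliptic equations}, Manuscripta Math. \textbf{37} (1982), 303--342.

\bibitem[HKM]{HKM} J. Heinonen, T. Kilpel\"ainen, and O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Oxford University Press, 1993.

\bibitem[HLMN]{HLMN} S. Hofmann, P. Le, J.M. Martell, and K. Nystr\"om, \emph{The weak-$A_\infty$ property of harmonic and $p$-harmonic measures implies uniform rectifiability}, Anal. PDE \textbf{10} (2017), 513--558.

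\bibitem[HMM]{HMM} S. Hofmann, J.M. Martell, and S. Mayboroda, \emph{Uniform rectifiability, Carleson measure estimates, and approximation of harmonic functions}, Duke Math. J. \textbf{165} (2016), 2331--2389.

\bibitem[KKiPT]{KKiPT} C. Kenig, B. Kirchheim, J. Pipher, and T. Toro, \emph{Square functions and the $A_\infty$ property of elliptic measures}, J. Geom. Anal. \textbf{26} (2016), 2383--2410.

\bibitem[KKoPT]{KKoPT} C. Kenig, H. Koch, J. Pipher, and T. Toro, \emph{A new approach to absolute continuity of elliptic measure, with applications to non-symmetric equations}, Adv. Math. \textbf{153} (2000), 231--298.

\bibitem[LSW]{LSW} W. Littman, G. Stampacchia, and H. Weinberger, \emph{Regular points for elliptic equations with discontinuous coefficients}, Ann. Scuola Norm. Sup. Pisa (3) \textbf{17} (1963), 43--77.

\bibitem[Mat]{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

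\bibitem[MM]{MM} L. Modica and S. Mortola, \emph{Construction of a singular elliptic-harmonic measure}, Manuscripta Math. \textbf{33} (1980), 81--98.

\bibitem[RR]{RR} F. and M. Riesz, \emph{\"Uber die Randwerte einer analytischen Funktion}, Comptes Rendus du Quatri\`eme Congr\`es des Math\'ematiciens Scandinaves (Stockholm, 1916), Uppsala, 1920.

\end{thebibliography}

\end{document}
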